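\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{typearea}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand{\IC}{\mathbf{C}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IQbar}{\overline{\mathbf{Q}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\leg}[2]{\bigl(\frac{#1}{#2}\bigr)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Number of Primes Dividing a Singular Modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded factor, the number of distinct primes dividing the norm of a singular modulus of discriminant $\Delta$. It follows that $|\Delta|\ll s^2(\log s)^3/\log\log s$ if the singular modulus is an $S$-unit for some set $S$ of $s$ primes, and that this bound is best possible. We also treat differences of singular moduli. The proof uses the recent zero-free half-plane for Dirichlet $L$-functions; without it a very sparse set of CM fields must be excluded.
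\end{abstract}
\maketitle

\section{Introduction}

The $j$-invariants of complex elliptic curves with complex multiplication are called singular moduli. The endomorphism ring of such a curve is an order in an imaginary quadratic field, so a singular modulus has a discriminant and a CM field. It is an algebraic integer; this and the other classical results that we use can be found in \cite{Lang}. For a non-zero algebraic integer $\alpha$ let $\omega(\alpha)$ be the number of distinct primes dividing its norm. For instance, $J=-640320^3$ has discriminant $-163$ and $\omega(J)=5$.

Answering a question of Masser, Habegger \cite{Habegger} proved that $\omega(J)\ge 1$ for all but finitely many singular moduli $J$. Bilu, Habegger, and K\"uhne \cite{BHK} showed that there are no exceptions, and Li \cite{Li} showed that no difference of singular moduli is a unit. Herrero, Menares, and Rivera-Letelier \cite{HMR} proved that $J-J_0$ is an $S$-unit for only finitely many $J$, when the singular modulus $J_0$ and the finite set of primes $S$ are fixed. Campagna \cite{Campagna} gave effective bounds for certain $S$. None of these results implies that $\omega(J)$ tends to infinity. We find its exact order of magnitude. The letters $\ell$ and $p$ always denote primes, and we put
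\[
\fS(\Delta)=\prod_{\ell\le|\Delta|,\ \ell\equiv 2 \bmod 3}\left(1+\Bigl(\frac{\Delta}{\ell}\Bigr)\frac1\ell\right).
\]

\begin{theorem}\label{thm:main}
Let $J$ be a singular modulus of discriminant $\Delta$ and CM field $K$. If $|\Delta|$ is sufficiently large, then
\[
\omega(J)\asymp
\begin{cases}
\fS(\Delta)\,|\Delta|^{1/2}(\log|\Delta|)^{-1/2} &\text{if } K\ne\IQ(\sqrt{-3}),\\
\fS(\Delta)\,|\Delta|^{1/2}(\log|\Delta|)^{-1}(\log\log|\Delta|)^{1/2} &\text{if } K=\IQ(\sqrt{-3}).
\end{cases}
\]
In the first case a positive proportion of the primes counted by $\omega(J)$ exceed $|\Delta|^{1/2+c}$, where $c>0$. All constants are absolute and effective.
\end{theorem}

In particular $\omega(J)=|\Delta|^{1/2+o(1)}$. Mertens' Theorem gives $\fS(\Delta)\gg(\log|\Delta|)^{-1/2}$, and this is the true order if $\Delta=-3p^2$. Together with Bertrand's postulate we obtain the following sharp bound for $S$-units.

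\begin{corollary*}
Let $s$ be large. Among the singular moduli that are $S$-units for some set $S$ of $s$ primes, the largest value of $|\Delta|$ has order of magnitude $s^2(\log s)^3/\log\log s$.
\end{corollary*}

The main tools are Iwaniec's half-dimensional sieve \cite{Iw76}, the bound of Duke, Friedlander, and Iwaniec \cite{DFI12} for Weyl sums of quadratic roots, and the following statement from Theorem 1.1 of OpenAI's preprint \cite{OAI}, which comes with a formalization in Lean:
\begin{equation}\label{eq:qrh}
\text{no Dirichlet $L$-function has a zero with real part greater than $7/8$.}
\end{equation}
As (\ref{eq:qrh}) is so recent, we have isolated its role. It is used in Lemma \ref{lem:regular}(i), and it makes the Bombieri--Vinogradov Theorem effective. The upper bounds do not need it. Lemma \ref{lem:regular}(ii) shows that, without (\ref{eq:qrh}) and apart from effectivity, Theorem \ref{thm:main} still holds for all large $|\Delta|\le Z$ outside of $O(\log\log Z)$ fields $K$.

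Theorem \ref{thm:main} is a special case of a result on differences. Let $J_1,J_2$ be singular moduli with discriminants $\Delta_1\neq\Delta_2$ and CM fields $K_1,K_2$. We put
\[
D=\Delta_1\Delta_2,\qquad X=\sqrt D,\qquad G=\gcd(\Delta_1,\Delta_2).
\]
Let $\rho(n)$ be the number of square roots of $D$ modulo $n$. Let $\cP$ be the set of odd primes $\ell$ with $\leg{\Delta_1}{\ell}=-1$ or $\leg{\Delta_2}{\ell}=-1$, and set
\[
V=\prod_{\ell\in\cP,\ \ell\le D}\left(1-\frac{\rho(\ell)}{\ell}\right).
\]
We keep this notation throughout, and note that $V\gg(\log X)^{-2}$.

\begin{theorem}\label{thm:diff}
Suppose that $X$ is sufficiently large in terms of $G$.
\begin{enumerate}
\item[(i)] If $K_1\ne K_2$, then $\omega(J_1-J_2)\asymp XV$. A positive proportion of the primes counted are at least $X^{1+\eta}$, where $\eta>0$.
\item[(ii)] If $K_1=K_2$, then $\omega(J_1-J_2)\asymp XV(\log\log X/\log X)^{1/2}$.
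\end{enumerate}
All constants are effective and depend only on $G$.
\end{theorem}

This covers the setting of \cite{HMR}, where one singular modulus is fixed. If $J_1=0$, then $\Delta_1=-3$, $G\le3$, and $V\asymp\fS(\Delta_2)(\log|\Delta_2|)^{-1/2}$. So Theorem \ref{thm:diff} implies Theorem \ref{thm:main}. For distinct CM fields we also obtain the correct exponent with no restriction on $G$.

\begin{theorem}\label{thm:uniform}
Uniformly over all pairs with $K_1\ne K_2$ we have $\omega(J_1-J_2)=D^{1/2+o(1)}$ as $D\to\infty$.
\end{theorem}

We do not obtain an asymptotic formula, nor uniformity in $G$ when $K_1=K_2$.

The link between the norm of $J_1-J_2$ and the integers $D-x^2$ is due to Gross and Zagier \cite{GZ}; see Howard--Yang \cite{HY}, Lauter--Viray \cite{LV}, and Li \cite{Li} for extensions. In Section \ref{sec:cong} we prove the qualitative version that we need, for arbitrary orders and a single Galois orbit. If $K_1\ne K_2$, it leads to a sieve problem of dimension $1/2$. Friedlander and Iwaniec \cite{FI78} studied a related problem for a fixed quadratic polynomial. Here the sieve by itself stops just short of primes of size $X$, while the exact order requires primes beyond this point. We pass it with a bilinear estimate modelled on \cite{Iw78,DFI95} and an argument modelled on Hooley's \cite{Hooley}. Grimmelt and Merikoski \cite{GM} proved estimates of this kind uniformly for negative discriminants; ours are positive and need not be fundamental. If $K_1=K_2$, then $D-x^2$ factors, and we follow Iwaniec's treatment \cite{Iw72} of shifted primes represented by a binary quadratic form.

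\section{Congruent Singular Moduli}\label{sec:cong}

We take $\sqrt{\Delta_i}$ in the upper half-plane, so $\sqrt{\Delta_1}\sqrt{\Delta_2}=-X$. We fix lattices $\Lambda_i\subset K_i$ with $j(\Lambda_i)=J_i$ and elliptic curves $E_i$ over $\IQbar$ with $E_i(\IC)=\IC/\Lambda_i$. Let $\delta_i$ be multiplication by $\sqrt{\Delta_i}$. In a positively oriented basis of $\Lambda_i$ we have
\[
\delta_i=\begin{pmatrix} b_i&2c_i\\-2a_i&-b_i\end{pmatrix},\qquad b_i^2-4a_ic_i=\Delta_i,\qquad \gcd(a_i,b_i,c_i)=1 .
\]
We call an integer $x$ \emph{admissible} at $\ell$ if
\begin{equation}\label{eq:adm}
2x=\tr(\delta_1g_\ell^{-1}\delta_2g_\ell)\quad\text{for some } g_\ell\in\SL_2(\IZ_\ell).
\end{equation}
This notion is independent of the bases and symmetric in $J_1,J_2$.

For $|x|<X$ let $B_x$ be the $\IQ$-algebra with generators $i_1,i_2$ and relations $i_1^2=\Delta_1$, $i_2^2=\Delta_2$, and $i_1i_2+i_2i_1=2x$. It is the definite quaternion algebra $(\Delta_1,(D-x^2)/\Delta_1)$, so it ramifies at an odd number of primes. It splits at every prime where $x$ is admissible, because $\delta_1$ and $g_\ell^{-1}\delta_2g_\ell$ satisfy its relations.

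\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(i)] Let $\ell\nmid2G$. If $\ell\notin\cP$ or $\ell\nmid D-x^2$, then $x$ is admissible at $\ell$.
\item[(ii)] If $\ell\in\cP$ divides $D-x^2$ and $x$ is admissible at $\ell$, then $\ell^2\mid D-x^2$ and $\ell\nmid x$.
\item[(iii)] For every $\ell$, some residue class modulo $\ell^4$ consists of integers admissible at $\ell$. If $\ell\mid G$ is odd, there is $\epsilon_\ell=\pm1$ such that all $x$ with $\leg x\ell=\epsilon_\ell$ are admissible at $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we may assume by symmetry that $\leg{\Delta_1}{\ell}$ is $1$ if $\ell\notin\cP$ and $-1$ if $\ell\in\cP$. A matrix over $\IZ_\ell$ of trace zero that is non-zero modulo $\ell$ has a cyclic vector. So the matrices of this kind with square $\Delta_2$ are exactly the $\mathrm{GL}_2(\IZ_\ell)$-conjugates of $\delta_2$. The determinant maps $\IZ_\ell[\delta_1]^\times$ onto $\IZ_\ell^\times$, so we may allow $g_\ell\in\mathrm{GL}_2(\IZ_\ell)$ in (\ref{eq:adm}) and take $\delta_1=\left(\begin{smallmatrix}0&\Delta_1\\1&0\end{smallmatrix}\right)$. The matrices $\delta$ with $\tr\delta=0$ and $\tr(\delta_1\delta)=2x$ are $x\Delta_1^{-1}\delta_1+\left(\begin{smallmatrix}u&-\Delta_1v\\v&-u\end{smallmatrix}\right)$. Hence $x$ is admissible if and only if
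\[
u^2-\Delta_1v^2=(D-x^2)/\Delta_1
\]
has a solution in $\IZ_\ell$ with $(x,u,v)\not\equiv0\bmod\ell$. If $\ell\notin\cP$, the left side represents every element of $\IZ_\ell$ primitively. If $\ell\in\cP$, it represents every unit and is anisotropic modulo $\ell$. This proves (i) and (ii).

For (iii) we choose the bases so that $\ell\nmid a_1a_2$. With $g_\ell=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, equation (\ref{eq:adm}) reads
\[
2a_1a_2x=a_2^2\Delta_1+a_1^2\Delta_2-y^2,\qquad y=a_2b_1-a_1b_2-2a_1a_2t .
\]
If $\ell$ is odd, then $y$ runs over $\IZ_\ell$ and both claims follow from Hensel's Lemma. If $\ell=2$, then $y^2$ takes all values in $1+8\IZ_2$ or all values in $4+32\IZ_2$.
\end{proof}

We put $M=(2G)^4$ and fix $x_0$ such that every $x\equiv x_0\bmod M$ is admissible at all $\ell\mid2G$.

At a place $v$ of $\IQbar$ above $p$ the curves $E_i$ have good reductions $\overline E_i$. For $\ell\ne p$ we identify $T_\ell\overline E_i=\Lambda_i\otimes\IZ_\ell=\IZ_\ell^2$. The two Weil pairings then agree, since both bases are positively oriented. So an isogeny $\phi:\overline E_1\to\overline E_2$ has a matrix $\phi_\ell$ of determinant $\deg\phi$.

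\begin{lemma}\label{lem:nec}
Suppose that $p\nmid2D$ divides the norm of $J_1-J_2$. Then there is an integer $x$ with $|x|<X$ that is admissible at all $\ell\ne p$, and that satisfies $p\mid X+x$ if $K_1=K_2$. Different primes $p$ give different $x$.
\end{lemma}

\begin{proof}
For some $v$ there is an isomorphism $\phi:\overline E_1\to\overline E_2$. Put $\iota=\phi^{-1}\delta_2\phi$. The trace of the endomorphism $\delta_1\iota$ is even, because $\delta_1$ and $\iota$ are scalar modulo $2$. We call it $2x$. Then $x$ is admissible at all $\ell\ne p$, and $\delta_1\iota+\iota\delta_1=2x$. The action on the tangent space gives $x\equiv-X$ modulo $v$.

If $\delta_1$ and $\iota$ commuted, they would generate the same quadratic field. As $\End(E_i)\otimes\IZ_\ell$ is the multiplier ring of the Tate module, the two conductors would agree at all $\ell\ne p$. Both are prime to $p$, so we would get $\Delta_1=\Delta_2$. Thus $\delta_1$ and $\iota$ are linearly independent, and $x^2<D$ since the degree is positive definite. Finally, $x$ determines $p$ as the only prime where $B_x$ ramifies.
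\end{proof}

For the converse let $L_i=K_i(J_i)$ be the ring class fields and $L=L_1\cap L_2$. Suppose for a moment that $K_1=K_2=K$. By class field theory $L$ is the ring class field of discriminant $-G$. We call an integer \emph{rich} if, for every $\gamma\in\Gal(L/K)$, it is divisible by at least $[L:K]$ distinct primes $\ell\nmid2D$ that split in $K$ and lie below a prime with Frobenius element $\gamma$.

\begin{lemma}\label{lem:suff}
Let $p\nmid2D$, and let $x$ with $|x|<X$ be admissible at all $\ell\ne p$. If $K_1=K_2$, assume also that $p\mid X+x$ and that $X-x$ is rich. Then $p$ divides the norm of $J_1-J_2$.
\end{lemma}

\begin{proof}
The algebra $B_x$ ramifies exactly at $p$ and $\infty$. It contains $K_1$ and $K_2$, so $p$ is inert in both. Moreover, $x$ is not admissible at $p$, so $p\mid D-x^2$ by Lemma \ref{lem:local}(i). In all cases we can thus fix $v$ above $p$ with $x\equiv-X$ modulo $v$. The curves $\overline E_i$ are supersingular, hence isogenous, and their endomorphism algebras are isomorphic to $B_x$. By the Skolem--Noether Theorem there is an isogeny $\phi:\overline E_1\to\overline E_2$ such that $\iota=\phi^{-1}\delta_2\phi$ satisfies $\delta_1\iota+\iota\delta_1=2x$. We may assume that $\phi$ is not divisible by $p$.

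We claim that $p\nmid\deg\phi$. The element $\iota$ is integral, so it lies in the unique maximal order $\End(\overline E_1)\otimes\IZ_p$. It acts on the tangent space by $x/\sqrt{\Delta_1}\equiv\sqrt{\Delta_2}$. If $p\mid\deg\phi$, then $\phi$ is the $p$-power Frobenius followed by a separable isogeny. Then $\delta_2\phi=\phi\iota$ gives $\sqrt{\Delta_2}\equiv(\sqrt{\Delta_2})^p$, which is false because $p$ is odd and inert in $K_2$.

Next we construct finite ideles $s$ of $K_1$ and $t$ of $K_2$, both units at $p$, such that
\begin{equation}\label{eq:st}
\Nm(t)=\deg(\phi)\Nm(s)\qquad\text{and}\qquad \phi_\ell s_\ell=t_\ell g_\ell\quad(\ell\ne p),
\end{equation}
with $g_\ell$ as in (\ref{eq:adm}). If $\ell\nmid2D\deg\phi$, which includes $\ell=p$, let $t_\ell=1$ and let $s_\ell$ be a unit of norm $1/\deg\phi$; for $\ell\neq p$ we take $g_\ell=\phi_\ell s_\ell$. For the remaining $\ell$ we take any $g_\ell$ as in (\ref{eq:adm}). The pairs $(\delta_1,\phi_\ell^{-1}\delta_2\phi_\ell)$ and $(\delta_1,g_\ell^{-1}\delta_2g_\ell)$ define two splittings of $B_x$ over $\IQ_\ell$. They are conjugate under a matrix $s_\ell$, which commutes with $\delta_1$. Then $t_\ell=\phi_\ell s_\ell g_\ell^{-1}$ commutes with $\delta_2$. Taking determinants gives (\ref{eq:st}).

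The curves $\IC/s\Lambda_1$ and $\IC/t\Lambda_2$ are linked to $E_1$ and $E_2$ by isogenies of degree prime to $p$. By (\ref{eq:st}) the quasi-isogeny between their reductions induced by $\phi$ identifies the Tate modules at all $\ell\ne p$. It is integral and invertible at $p$, so it is an isomorphism. Thus $j(s\Lambda_1)\equiv j(t\Lambda_2)$ modulo $v$. By the main theorem of complex multiplication these numbers are $\sigma_1(J_1)$ and $\sigma_2(J_2)$, where $\sigma_i\in\Gal(L_i/K_i)$ are the Artin symbols of $s^{-1}$ and $t^{-1}$. It remains to arrange that $\sigma_1$ and $\sigma_2$ agree on $L$, for then they extend to a single automorphism of $\IQbar$.

Suppose $K_1\ne K_2$. We use a well-known argument, cf.~\cite{Edixhoven}. An automorphism of $\IQbar$ that moves $K_i$ is an involution on $L_i$ and acts on $\Gal(L_i/K_i)$ by inversion. Choose one that fixes $K_1$ and moves $K_2$. Conjugation by it fixes any $\gamma\in\Gal(\IQbar/K_1K_2)$ on $L_1$ and inverts $\gamma$ on $L_2$. So every element of $\Gal(L/\IQ)$ has order at most $2$, and $L/\IQ$ is abelian. On $L$, the maps $\sigma_1$ and $\sigma_2$ are therefore the Artin symbols over $\IQ$ of $\Nm(s)^{-1}$ and $\Nm(t)^{-1}$. They agree because $\deg\phi$ is a positive rational number.

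Suppose $K_1=K_2=K$. By (\ref{eq:st}), Hasse's Norm Theorem, and Hilbert's Theorem 90, we have $t/s\in K^\times y/\overline y$ for an idele $y$. The Artin symbol of $y\overline y$ in $\Gal(L/K)$ is trivial, so that of $t/s$ is a square $\gamma^2$. Let $\ell$ be one of the prime factors of $X-x$ attached to $\gamma$ by richness. We change both bases by elements of $\SL_2(\IZ_\ell)$ so that $K\otimes\IQ_\ell=\IQ_\ell\times\IQ_\ell$ acts coordinatewise. If $\alpha,\alpha'$ are the diagonal entries of $g_\ell$, then (\ref{eq:adm}) reads $X-x=2X\alpha\alpha'$. So $\ell\mid\alpha\alpha'$, and
\[
\diag(u,1)\,g_\ell\,\diag(1,u^{-1})\in\SL_2(\IZ_\ell)
\]
for one of $u=\ell^{\pm1}$. Hence (\ref{eq:st}) persists if we replace $s_\ell$ by $s_\ell(1,u^{-1})$ and $t_\ell$ by $t_\ell(u^{-1},1)$. This multiplies the symbol of $t/s$ by $\gamma^2$ or $\gamma^{-2}$. We can make this change independently at $[L:K]$ primes, and the resulting exponents of $\gamma^2$ cover $[L:K]+1$ consecutive integers. So we can make the symbol of $t/s$ trivial.
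\end{proof}

\begin{lemma}\label{lem:parity}
Suppose $K_1=K_2$, $|x|<X$, and $x\equiv x_0\bmod M$. Then $X-x$ has an even number of prime factors in $\cP$, counted with multiplicity.
\end{lemma}

\begin{proof}
Write $K=K_1$. Through our bases, $g_\ell\in\SL_2(\IZ_\ell)$ defines a map $y\mapsto\alpha y+\beta\overline y$ on $K\otimes\IQ_\ell$. Its determinant $c=\Nm\alpha-\Nm\beta$ is the ratio of the covolumes of $\Lambda_2$ and $\Lambda_1$, a positive rational number independent of $\ell$. Equation (\ref{eq:adm}) becomes $x=-X(\Nm\alpha+\Nm\beta)/c$, that is, $X-x=2X\Nm(\alpha)/c$. So $2cX(X-x)$ is a local norm from $K$ wherever $x$ is admissible. For our $x$ this holds at all $\ell\notin\cP$ by Lemma \ref{lem:local}, and the number is also a norm at $\infty$.

Let $\ell\in\cP$. It is inert in $K$. There is $x'$ with $\ell\nmid D-x'^2$, and $x'$ is admissible at $\ell$, so $2cX$ has even valuation at $\ell$. The lemma now follows from the product formula for the Hilbert symbol.
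\end{proof}

\section{The Half-Dimensional Sieve}

From now on $X$ is large, and $o(1)$ refers to $X\to\infty$.

We recall the Fundamental Lemma, Lemma 6.3 in \cite{IK}. Let $P$ be a product of distinct primes below $z$, let $s\ge1$, and let $g$ be multiplicative with $0\le g(\ell)\le\min\{C/\ell,1-1/C\}$. There are $\xi_d^\pm\in[-1,1]$, supported on $d\mid P$ with $d\le z^s$, such that $\xi_1^\pm=1$ and, for all $m\ge1$,
\begin{equation}\label{eq:fl}
\sum_{d\mid m}\xi^-_d\le 1_{(m,P)=1}\le\sum_{d\mid m}\xi^+_d,\qquad
\sum_d\xi_d^\pm g(d)=\bigl(1+O_C(\exp(-s))\bigr)\prod_{\ell\mid P}(1-g(\ell)).
\end{equation}
We call the following consequence the \emph{upper bound sieve}. If a set of integers lies in an interval of length $H\ge X^{1/4}$ and avoids a proportion $g(\ell)$ of the classes modulo $\ell^2$ for each $\ell<X^{1/20}$, then it has $O_C(H\prod_{\ell<X^{1/20}}(1-g(\ell)))$ elements. Extending the product to a fixed power of $X$ changes it by a bounded factor.

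Let $\cP_0$ be the set of odd primes with $\leg{\Delta_1}{\ell}=\leg{\Delta_2}{\ell}=-1$, and let $P(z)$ be the product of those below $z$. Let $Q$ be the product of the primes in $\cP$ that divide $D$. We have $\rho(\ell)=2$ on $\cP_0$, $\rho(\ell)=1$ for $\ell\mid Q$, and $\rho(\ell)=0$ on the rest of $\cP$. Thus
\begin{equation}\label{eq:V}
V\asymp\frac{\varphi(Q)}{Q}V_0(X)\qquad\text{where}\qquad V_0(z)=\prod_{\ell\mid P(z)}\Bigl(1-\frac2\ell\Bigr).
\end{equation}
We call a multiplicative function $g$ with $0\le g(\ell)\le2/\ell$ on $\cP_0$ \emph{$\sigma$-regular} if
\[
\Biggl|\sum_{\ell\in\cP_0,\ u\le\ell<v}g(\ell)-\frac12\log\frac{\log v}{\log u}\Biggr|\le\sigma\qquad\text{whenever } X^\sigma\le u<v\le X.
\]
The next lemma is Iwaniec's lower bound. We keep one non-negative term that is usually discarded.

\begin{lemma}\label{lem:sieve}
Let $\epsilon>0$, and let $\sigma$ be small and $X$ large in terms of $\epsilon$. Suppose that $g$ is $\sigma$-regular and that $X^\epsilon\le z\le Y=z^s\le X$ with $s\le2$. Then there are $\lambda_d\in[-1,1]$, supported on $d\mid P(z)$ with $d\le YX^\epsilon$, such that
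\begin{gather}
\sum_d\lambda_dg(d)\ge\Bigl(\tfrac12\sqrt{s-1}-\epsilon\Bigr)\prod_{\ell\mid P(z)}(1-g(\ell)),\label{eq:mainterm}\\
1_{(m,P(z))=1}\ge\sum_{d\mid m}\lambda_d+\psi(m)\quad\text{for all } m\ge1.\label{eq:pointwise}
\end{gather}
Here $\psi(m)$ counts the pairs $p_1,p_2\in\cP_0$ with $X^\epsilon\le p_2<p_1<z$, $p_1p_2^2\ge Y$, $p_1p_2\mid m$, and $(m,P(p_2))=1$.
\end{lemma}

\begin{proof}
Let $0<\tau<\epsilon^2$ and $z_0=X^\tau$. Let $\mathcal D$ consist of the products $p_1\cdots p_r$, $r\ge0$, of primes $z>p_1>\cdots>p_r\ge z_0$ in $\cP_0$ with $p_1\cdots p_{i-1}p_i^2<Y$ for all even $i\le r$. Its elements are at most $Y$. Iterating Buchstab's identity gives Rosser's identity
\[
1_{(m,P(z))=1}=1_{(m,P(z_0))=1}\sum_{d\mid m,\ d\in\mathcal D}\mu(d)+\sum_{r\text{ even}}\psi_r(m).
\]
Here $\psi_r(m)$ counts the divisors $p_1\cdots p_r$ of $m$ with $(m,P(p_r))=1$ for which the condition first fails at $i=r$. Clearly $\psi_2\ge\psi$. We take $\xi^\pm$ from (\ref{eq:fl}) for $P(z_0)$, supported up to $X^{\sqrt\tau}$. For $d\in\mathcal D$ and $d'\mid P(z_0)$ we put $\lambda_{dd'}=\xi^-_{d'}$ if $\mu(d)=1$, and $\lambda_{dd'}=-\xi^+_{d'}$ otherwise. This gives (\ref{eq:pointwise}).

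Put $\Sigma=\sum_{d\in\mathcal D}\mu(d)g(d)$, and let $\Pi$ be the product of the $1-g(\ell)$ over $\ell\in\cP_0\cap[z_0,z)$. Both $\Pi^{-1}$ and $\sum_{d\in\mathcal D}g(d)$ are $O(\tau^{-2})$. So
\[
\sum_d\lambda_dg(d)=\Bigl(\frac\Sigma\Pi+O\bigl(\tau^{-4}\exp(-\tau^{-1/2})\bigr)\Bigr)\prod_{\ell\mid P(z)}(1-g(\ell)).
\]
We fix $\tau$ so that the error is below $\epsilon/2$, and we assume $\sigma\le\tau$. Define $\Sigma^*$ and $\Pi^*$ in the same way, but with all primes from $z_0$ on and with the density $1/(2\ell)$. Only $r\le1/\tau$ occurs in $\Sigma$, and each $p_i$ runs over an interval when the others are fixed. Changing the density in one variable at a time gives $\Sigma/\Pi=\Sigma^*/\Pi^*+O_\tau(\sigma)+o(1)$. The new density has dimension $1/2$. Therefore \cite{Iw76}, see also Chapters 11 and 14 of \cite{Opera}, gives
\[
\frac{\Sigma^*}{\Pi^*}\ge\Bigl(\frac{\exp\gamma}{\pi s}\Bigr)^{1/2}\int_1^s\frac{dt}{\sqrt{t(t-1)}}-o(1)\ge\tfrac12\sqrt{s-1}-o(1),
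\]
where $\gamma$ is Euler's constant. This proves (\ref{eq:mainterm}).
\end{proof}

\begin{lemma}\label{lem:regular}
Let $0<\sigma<1$, $K_1\ne K_2$, and $g(\ell)=2/\ell$.
\begin{enumerate}
\item[(i)] The function $g$ is $\sigma$-regular if $X$ is large in terms of $\sigma$.
\item[(ii)] Let $\Delta_1=-3$. Independently of (\ref{eq:qrh}), the discriminants with $|\Delta_2|\le Z$ for which $g$ is not $\sigma$-regular belong to $O_\sigma(\log\log Z)$ fields.
\end{enumerate}
\end{lemma}

\begin{proof}
The characters $\chi_i=\leg{\Delta_i}{\cdot}$ and $\chi_1\chi_2$ are non-principal, of modulus at most $X^2$. On the primes not dividing $2D$, the indicator function of $\cP_0$ is $(1-\chi_1-\chi_2+\chi_1\chi_2)/4$. By (\ref{eq:qrh}) and the explicit formula, each of these characters $\chi$ satisfies $\sum_{\ell\le y}\chi(\ell)\log\ell\ll y^{7/8}\log^2(Xy)$. Partial summation and Mertens' Theorem give (i).

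Part (ii) is a standard application of the Hal\'asz--Selberg method; constants may depend on $\sigma$. It suffices to show that $O(1)$ fields occur with $T\le X\le T^2$, for large $T$. If $g$ is not $\sigma$-regular, then the primitive character $\chi$ of $K_2$ or of $\IQ(\sqrt D)$ satisfies $|\sum_{u\le\ell<v}\chi(\ell)/\ell|>\sigma/4$. By Mertens' Theorem we may take $u,v$ from a fixed set of $O(1)$ points in $[T^\sigma,T^2]$. The character $\chi$ determines $K_2$ and has conductor at most $T^4$.

Fix $u,v$ and put $k=\lceil20/\sigma\rceil$. Take $\xi^+$ from (\ref{eq:fl}) for all primes below $T^\sigma$ and $s=1$. The form
\[
\langle\alpha,\beta\rangle=\sum_{T^{20}\le n\le T^{2k}}\frac{\alpha(n)\beta(n)}{n}\sum_{d\mid n}\xi_d^+
\]
is positive semi-definite, and $\langle1,1\rangle\ll1$. There are $O(T^4)$ real primitive characters of conductor at most $T^4$. Two distinct ones satisfy $\langle\chi,\chi'\rangle\ll T^{-11}$ by partial summation, so their Gram matrix has bounded norm. We have $(\sum_{u\le\ell<v}\chi(\ell)/\ell)^k=\langle\chi,\beta\rangle$ for some $0\le\beta\le k!$ independent of $\chi$. Hence $\sum_\chi\langle\chi,\beta\rangle^2\ll\langle\beta,\beta\rangle\ll1$, and only $O(1)$ characters occur.
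\end{proof}

\section{Roots of Quadratic Congruences}

In this section $K_1\ne K_2$, so $D=D_0f^2$ with a fundamental discriminant $D_0>1$. We put $\theta=10^{-6}$, $\kappa=\theta/100$, $e(t)=\exp(2\pi\sqrt{-1}\,t)$, and
\[
W_h(c)=\sum_{\nu\bmod c,\ \nu^2\equiv D_0}e(h\nu/c).
\]
A \emph{test function at scale $Y$} is a smooth function $F$ supported in $[Y,8Y]$ with $F^{(j)}\ll_jY^{-j}$ for all $j\geq0$.

Theorem 1.1 of \cite{DFI12} states the following. If $h,q,Y\ge1$ and $F$ is smooth and supported in $[Y,2Y]$ with $|F(y)|\le1$ and $y^2|F''(y)|\le1$, then
\begin{equation}\label{eq:dfi}
\sum_{c\equiv0\bmod q}F(c)W_h(c)\ll h^{1/4}\bigl(Y+h\sqrt{D_0}\bigr)^{3/4}D_0^{1/8-1/1332}
\end{equation}
with an absolute constant. This saves too little if $f$ is much larger than $D_0$. In that range we use Hooley's method.

\begin{lemma}\label{lem:weyl}
Let $F$ be a test function at scale $Y\in[1,X^{1+\theta}]$. Let $h,q,R$ be integers with $0<|h|\sqrt{D_0}\le X^{1+\theta}$, $q\ge1$, and $1\le R\le X^3$. Then
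\[
\sum_{(n,R)=1}F(qn)W_h(qn)\ll X^{1-\theta}.
\]
\end{lemma}

\begin{proof}
By M\"obius inversion it suffices to prove the bound $O(X^{1-2\theta})$ for $R=1$ and all $q$. We may assume $h>0$. If $D_0\ge X^{1/50}$, we use (\ref{eq:dfi}) and a partition of unity. If $q>X^{1/20}$ or $Y<X^{1-3\theta}$, the trivial bound $|W_h(c)|\le X^{o(1)}$ is enough. We now exclude these cases.

Call an integral form $\Phi=Ar^2+2Brs+Cs^2$ with $B^2-AC=D_0$ reduced if $A,C>0$ and $2B>A+C$. Then $A+2B+C\le4D_0$, so there are $O(D_0^2)$ reduced forms. We use reduction theory, \S\S13--14 of \cite{Zagier}, which cuts a cone of positive vectors along the lattice points on the boundary of their convex hull. It shows that the pairs $(c,\nu\bmod c)$ with $c>0$ and $\nu^2\equiv D_0$ correspond bijectively to the triples $(\Phi,r,s)$ with $\Phi$ reduced and $r>0$, $s\ge0$ coprime. Here a matrix in $\SL_2(\IZ)$ with first column $(r,s)$ transforms $\Phi$ into a form with first coefficients $c$ and $2\nu$. So $c=\Phi(r,s)\ge r^2+s^2$ and
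\[
\frac\nu c\equiv\frac{\overline r}{s}-\frac{Ar+Bs}{s\,\Phi(r,s)}\equiv-\frac{\overline s}{r}+\frac{Br+Cs}{r\,\Phi(r,s)}\mod 1,
\]
where a bar denotes an inverse modulo the denominator.

For $r\le s$ we use the first expression and fix $\Phi$, $s$, and $r$ modulo $q$. As a function of $r\in(0,s]$, the factor $F(\Phi)e(-h(Ar+Bs)/(s\Phi))$ is bounded and has total variation $O(1+hD_0/Y)$. By completion and Weil's bound, the sum of $e(h\overline r/s)$ over any progression in $(0,s]$ is at most $X^{o(1)}s^{1/2}(h,s)^{1/2}$ in modulus. The range $s<r$ is symmetric. The whole sum is therefore
\[
\ll X^{o(1)}D_0^2\,q\,(1+hD_0/Y)\,Y^{3/4}\ll X^{9/10}.\qedhere
\]
\end{proof}

We fix a smooth non-zero function $w$ with values in $[0,1]$ and support in $[1/4,1/2]$. For $k\ge1$ and $c\le X^2$ with $(c,2Dk)=1$ we put
\[
r(c;y,k)=\sum_{\substack{x\equiv y\bmod k\\ c\,\mid\, D-x^2}}w\Bigl(\frac xX\Bigr)-\frac{\widehat w(0)X\rho(c)}{kc}.
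\]
Counting in progressions and the divisor bound for $D-x^2$ give
\begin{equation}\label{eq:trivial}
|r(c;y,k)|\le X^{o(1)}\qquad\text{and}\qquad\sum_c|r(c;y,k)|\le X^{o(1)}(1+X/k).
\end{equation}
By Poisson summation,
\begin{equation}\label{eq:poisson}
r(c;y,k)=\frac{X}{kc}\sum_{h\ne0}\widehat w\Bigl(\frac{hX}{kc}\Bigr)e\Bigl(\frac{hy\overline c}{k}\Bigr)\sum_{\nu\bmod c,\ \nu^2\equiv D}e\Bigl(\frac{h\nu\overline k}{c}\Bigr).
\end{equation}

\begin{lemma}\label{lem:bilinear}
If $|\alpha_n|,|\beta_p|\le1$, then uniformly in $y$ and $k$ we have
\[
\sum_{n\le X^{1-6\kappa}}\ \sum_{p\le X^{11\kappa}}\alpha_n\beta_p\,r(np;y,k)\ll X^{1-\kappa/4},
\]
where the sum is restricted to $p\nmid n$ and $(np,2Dk)=1$.
\end{lemma}

\begin{proof}
By (\ref{eq:trivial}) we may assume $k\le X^{\kappa/3}$. Consider the part of the sum with $N\le n<2N$ and $Z\le p<2Z$. Put $\epsilon=\kappa/100$ and $H=kNZX^{\epsilon-1}$, so $H<Z$. The terms with $|h|>H$ in (\ref{eq:poisson}) are negligible, and we may assume $H\ge1$. Let $B$ be the contribution of the other terms. For a root $\nu_1$ of $D$ modulo $n$ we set
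\[
T(n,\nu_1,y)=\sum_{p\nmid n}\ \sum_{0<|h|\le H}\beta_p\frac Zp\,\widehat w\Bigl(\frac{hX}{knp}\Bigr)e\Bigl(\frac{hy\overline{np}}{k}\Bigr)\sum_\nu e\Bigl(\frac{h\nu\overline k}{np}\Bigr),
\]
where $\nu$ runs over the roots modulo $np$ above $\nu_1$. Let $F\ge1_{[N,2N]}$ be a test function at scale $N/2$. The Cauchy--Schwarz inequality and positivity give
\[
|B|^2\ll X^{3\epsilon}\frac{N}{H^2}\sum_{(n,2Dk)=1}F(n)\sum_{\nu_1}\ \sum_{y'\bmod k}|T(n,\nu_1,y')|^2 .
\]
We expand the square into a sum over $(p,h)$ and $(p',h')$. The terms with $p=p'$ contribute $O(X^\epsilon kNZH^2)$ to the triple sum.

Let $p\ne p'$. The sum over $y'$ vanishes unless $hp'-h'p=kl$ with $l\in\IZ$, in which case it equals $k$. We have $l\ne0$ because $0<|h|<p$, and $|l|\le X^{17\kappa}$. The two roots combine into a root $\nu$ of $D$ modulo $npp'$, and the remaining phase is $e(l\nu/(npp'))$. Its sum over all roots is $W_{lf}(npp')$. As $\widehat w$ is a Schwartz function, the weight is a test function in the variable $npp'$. Lemma \ref{lem:weyl} with $q=pp'$ and $R=2Dkpp'$ bounds the sum over $n$ by $O(X^{1-\theta})$. Thus
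\[
|B|^2\ll X^{4\epsilon}k\bigl(N^2Z+NZ^2X^{1-\theta}\bigr)\ll X^{2-2\kappa/3+4\epsilon}.
\]
We conclude by summing over $O(\log^2X)$ dyadic ranges.
\end{proof}

\begin{lemma}\label{lem:window}
Let $X^{1-\kappa}\le N\le X^{1+\kappa}$. Consider the integers $x$ with $(x,Q)=1$ and $(D-x^2,P(X^\kappa))=1$ such that $D-x^2$ has a prime factor in $\cP_0\cap[N,2N]$. The sum of $w(x/X)$ over them is $O(XV/\log X)$.
\end{lemma}

\begin{proof}
Let $F\ge1_{[N,2N]}$ be a test function at scale $N/2$. We give the weight $F(n)w(x/X)$ to each pair $(n,x)$ with $(n,2D)=(x,Q)=1$ and $n\mid D-x^2$. We sift by the odd primes $\ell<X^\kappa$ with $\leg D\ell=1$. Such a prime removes the pair if $\ell\in\cP_0$ and $\ell\mid D-x^2$, or if $\ell\notin\cP_0$ and $\ell\mid n$. It suffices to bound the weight that survives.

Let $d=d_0d_1\le X^\kappa$ be a product of distinct sifting primes, where $d_0$ collects those in $\cP_0$. Put $A'=\widehat w(0)X\varphi(Q)/Q$. The pairs removed by every $\ell\mid d$ have weight
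\[
T_d=\sum_{(n,2D)=1,\ d_1\mid n}F(n)\Biggl(A'\frac{\rho([n,d_0])}{[n,d_0]}+\sum_{k\mid Q}\mu(k)\,r([n,d_0];0,k)\Biggr),
\]
where $[n,d_0]$ is the least common multiple.

We first bound the remainders. Fix $k$ and $d_2=d_0/(n,d_0)$. Then $c=[n,d_0]=nd_2$ runs over the multiples of $d$ with $(c/d,2Dd_2)=1$. If $k>X^{3\kappa}$ we use (\ref{eq:trivial}). Otherwise we use (\ref{eq:poisson}), where $|h|>X^{6\kappa}$ is negligible. Write $k=k_1k_2$ with $k_1=(k,f)$. Then $k_2$ is a square-free divisor of $D_0$, and the sum over $\nu$ in (\ref{eq:poisson}) equals $W_{hf/k_1}(ck_2)$. As $X/c\ll X^\kappa$, Lemma \ref{lem:weyl} with $q=dk_2$ bounds the sum over $c$ by $O(X^{1+\kappa-\theta})$ for each $h$. So the remainders contribute $O(X^{1-2\kappa})$ to $T_d$.

For the main term we compare Euler factors and find
\[
\sum_{(n,2D)=1,\ d_1\mid n}\frac{\rho([n,d_0])}{[n,d_0]}\,n^{1-s}=\mathcal Z(s)\prod_{\ell\mid d}g_s(\ell),\qquad
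g_s(\ell)=\frac{2}{\ell^s+1}+1_{\ell\in\cP_0}\frac2\ell\cdot\frac{\ell^s-1}{\ell^s+1}.
\]
Here $\mathcal Z(s)$ is $\zeta(s)L(s,\chi)/\zeta(2s)$ without its Euler factors at $2D$, and $\chi=\leg{D_0}{\cdot}$. We apply Mellin inversion and move the contour to $\mathrm{Re}(s)=0.51$. There Burgess's bound, see Chapter 12 of \cite{IK}, gives $L(s,\chi)\ll|s|X^{3/8+o(1)}$. Hence
\[
T_d=A'\bigl(\mathcal R\,g_1(d)+O(X^{-1/10})\bigr)+O(X^{1-2\kappa}),
\]
where $g_1$ is extended multiplicatively and the residue $\mathcal R\ge0$ is independent of $d$. The case $d=1$ of this contour shift and the mean value bound for non-negative multiplicative functions, Theorem 01 of \cite{HT}, give
\[
\mathcal R\ll X^{-1/10}+\frac1N\sum_{n\le4N,\ (n,2D)=1}\rho(n)\ll\frac1{\log X}\prod_{\ell<X^\kappa,\ (\frac D\ell)=1}\Bigl(1+\frac2\ell\Bigr).
\]
The product of the $1-g_1(\ell)$ over the sifting primes equals $V_0(X^\kappa)\prod_\ell\frac{\ell-1}{\ell+1}$. So (\ref{eq:fl}) with $s=1$ bounds the surviving weight by $O(A'V_0(X^\kappa)/\log X+X^{1-\kappa})$. The lemma follows from (\ref{eq:V}).
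\end{proof}

\section{Proof of Theorem \ref{thm:diff}}

In this section the implied constants and the positive constants $c_1,c_2,\ldots$ depend only on $G$. The parameters $\eta$ and $\epsilon$ will be fixed in terms of $G$, and $X$ is large in terms of them.

\begin{proof}[Proof of part (i)]
We begin with the upper bound. We may ignore the primes $p\le X^{1/2}$ and those dividing $2D$. Lemma \ref{lem:nec} maps the others injectively to integers $|x|<X$ that are admissible at all $\ell\le X^{1/2}$. By Lemma \ref{lem:local}(ii), these $x$ avoid a proportion $1/\ell$ of the classes modulo $\ell^2$ if $\ell\mid Q$, and a proportion $2/\ell-2/\ell^2$ if $\ell\in\cP_0$. The upper bound sieve shows that their number is $O(XV)$.

For the lower bound let $0<2\epsilon<\eta<\kappa$ and $g(d)=\rho(d)/d$. Fix $\sigma\le\kappa/10$ small enough for Lemma \ref{lem:sieve}. By Lemma \ref{lem:regular}(i), $g$ is $\sigma$-regular. Put $a_x=w(x/X)$ if $x\equiv x_0\bmod M$ and $(x,Q)=1$, and $a_x=0$ otherwise. For $(d,2D)=1$ we have
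\[
A_d=\sum_{x:\ d\,\mid\, D-x^2}a_x=Ag(d)+\sum_{k\mid Q}\mu(k)\,r(d;y_k,Mk),\qquad A=\frac{\widehat w(0)X\varphi(Q)}{MQ},
\]
where $y_k\equiv x_0\bmod M$ and $k\mid y_k$. Let $S(z)$ be the sum of the $a_x$ with $(D-x^2,P(z))=1$. Lemma \ref{lem:sieve} with $z=Y=X^{1-\eta}$ and (\ref{eq:trivial}) give
\begin{equation}\label{eq:S}
S(X^{1-\eta})\ge-c_1\epsilon XV+\sum_xa_x\psi(D-x^2).
\end{equation}

The gain comes from the last sum. We keep only the pairs of primes in $\cP_0$ with
\[
X^{1-20\kappa}\le p_1<X^{1-19\kappa}\qquad\text{and}\qquad X^{10\kappa}\le p_2<X^{11\kappa};
\]
they satisfy $p_1p_2^2\ge X$. Let $\lambda'_d$ be the weights of Lemma \ref{lem:sieve} for $z=X^{11\kappa}$ and $Y=X^{12\kappa}$. We apply (\ref{eq:pointwise}) to the part of $D-x^2$ prime to $p_2$ and get
\[
\sum_xa_x\psi(D-x^2)\ge\sum_{p_1,p_2}\ \sum_{d:\ p_2\nmid d}\lambda'_dA_{dp_1p_2}.
\]
The product $n=dp_1$ is at most $X^{1-6\kappa}$ and determines $d$ and $p_1$. By Lemma \ref{lem:bilinear} the remainders contribute $O(X^{1-\kappa/5})$. Dropping the condition $p_2\nmid d$ from the main term costs $O(X^{1-\kappa})$. Regularity gives $\sum g(p_1)\gg1$ and $\sum g(p_2)\gg1$, and (\ref{eq:mainterm}) gives $\sum\lambda'_dg(d)\ge V_0(X^{11\kappa})/7$. So the last sum in (\ref{eq:S}) is at least $2c_2XV$. We require $c_1\epsilon\le c_2$ and obtain $S(X^{1-\eta})\ge c_2XV$.

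Next we cover $[X^{1-\eta},X^{1+\eta}]$ by $O(\eta\log X)$ dyadic intervals. Lemma \ref{lem:window} yields
\[
S(X^{1+\eta})\ge(c_2-c_3\eta)XV,
\]
and we fix $\eta$ with $c_3\eta\le c_2/2$.

Let $x$ contribute to $S(X^{1+\eta})$. By Lemma \ref{lem:local} it is admissible at all primes, except possibly at the prime factors of $D-x^2$ in $\cP_0$. There is at least one such factor $p$, because $B_x$ ramifies at some prime. There is at most one, because $0<D-x^2<X^2$. By Lemma \ref{lem:suff}, $p$ divides the norm of $J_1-J_2$. As $p\ge X^{1+\eta}$, it arises from at most two values of $x$. We have thus found $\gg XV$ primes $p\ge X^{1+\eta}$.
\end{proof}

\begin{proof}[Proof of part (ii)]
Now $X$ is an integer, and the discriminant of $K=K_1=K_2$ divides $G$. The set $\cP$ consists of the primes $\ell\nmid2G$ inert in $K$, and $\cP_0$ consists of those that do not divide $X$. We put
\[
V_1=\prod_{\ell\mid P(X)}\Bigl(1-\frac1\ell\Bigr)\asymp\frac{Q}{\varphi(Q)}(\log X)^{-1/2},\qquad\Omega=\frac{XV_1}{\log X}=X(\log X)^{-3/2+o(1)}.
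\]
By (\ref{eq:V}) we must show that $\omega(J_1-J_2)\asymp\Omega(\log\log X)^{1/2}$.

For the upper bound we may assume $p>X/\log X$ and $p\nmid2D$. Lemma \ref{lem:nec} gives $X+x=up$ with $1\le u\le2\log X$ and $p\le 2X/u$. By Lemma \ref{lem:local}(ii), a prime $\ell\in\cP$ other than $p$ divides at most one of $X\pm x$, and it divides neither $u$ nor $2X-up$ exactly once. For given $u$ we use this condition at the $\ell\in\cP_0$ with $\ell\nmid u$, together with the primality of $p$. The upper bound sieve leaves $O(\Omega/\varphi(u))$ values of $p$. The sum of $1/\varphi(u)$ over the possible $u$ is
\[
\ll\prod_{\ell\le2\log X,\ \ell\notin\cP}\Bigl(1+\frac1\ell\Bigr)\ll(\log\log X)^{1/2}.
\]

For the lower bound put $b=(X+x_0,M)$ and choose $y_0$ prime to $M$ with $by_0\equiv X+x_0\bmod M$. Let $\mathcal U$ be the set of $u\le(\log X)^{1/10}$ that are prime to $M$ and have no prime factor in $\cP$. Comparison with the full harmonic sum gives $\sum_{u\in\mathcal U}1/u\gg(\log\log X)^{1/2}$. For $u\in\mathcal U$ we consider the primes
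\[
\frac{X}{2bu}<p\le\frac{X}{bu}\qquad\text{with}\qquad up\equiv y_0\bmod M,\quad p\nmid X.
\]
The integer $x=bup-X$ satisfies $|x|<X$ and $x\equiv x_0\bmod M$. The number $m=X-x=2X-bup$ is prime to $Q$. Let $\Pi_u$ be the set of these $p$ for which $m$ is rich and has no prime factor in $\cP$. By Lemmas \ref{lem:local} and \ref{lem:suff}, every $p\in\Pi_u$ divides the norm of $J_1-J_2$. We claim that $\#\Pi_u\gg\Omega/u$.

Let $0<\eta<1/100$. The function $g=1/\varphi$ is $\sigma$-regular for any fixed $\sigma$ and large $X$, by Mertens' Theorem in progressions. We apply Lemma \ref{lem:sieve} to $m$ with $\epsilon=\eta$, $z=X^{1/2-3\eta}$, and $Y=X^{1/2-2\eta}$. The Bombieri--Vinogradov Theorem bounds the remainders by $O(X(\log X)^{-10})$. So at least $c_4\eta^{1/2}\Omega/u$ of our primes satisfy $(m,P(z))=1$. By Lemma \ref{lem:parity}, such an $m$ has either no prime factor in $\cP$ or exactly two.

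We bound the number of $p$ of the second kind. Write $2X/(bu)=N/u'$ in lowest terms. Then $N-u'p$ is prime to $Nu'$, and
\[
N=u'p+vq_1q_2
\]
with primes $z\le q_1\le q_2$. Here $q_1\le(2X)^{1/2}$, and $v\le2X^{6\eta}$ is prime to $Nu'$ and has no prime factor in $\cP$. For fixed $v$ and $q_1$, the positive integer solutions $(p,q_2)$ are parametrized by an interval of length $N/(u'vq_1)\ge X^{1/4}$. Primality excludes one class modulo each small odd $\ell$, and two if $\ell\nmid Nu'v$. So the number of solutions in primes is
\[
\ll\frac{X}{uvq_1\log^2X}\prod_{\ell\mid Nu'v}\Bigl(1+\frac1\ell\Bigr).
\]
We have $\sum1/q_1\ll\eta$. No prime factor of $Nu'$ lies in $\cP_0$, and $(v,Nu')=1$, so
\[
\sum_v\frac1v\prod_{\ell\mid Nu'v}\Bigl(1+\frac1\ell\Bigr)\ll\prod_{\ell\le2X,\ \ell\notin\cP_0}\Bigl(1+\frac1\ell\Bigr)\ll V_1\log X.
\]
Thus at most $c_5\eta\Omega/u$ primes are of the second kind. We fix $\eta$ with $c_5\eta\le c_4\eta^{1/2}/2$.

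To prove the claim it remains to ensure richness. For each $\gamma\in\Gal(L/K)$, the split primes below a prime with Frobenius element $\gamma$ have positive density by Chebotarev's Theorem. We distribute them cyclically into $[L:K]$ sets, each of positive density. These sets depend only on $G$. If $m$ is not rich, then one of them contains no prime factor $\ell\nmid2D$ of $m$. We apply the upper bound sieve to the primality of $p$ and to the primes $\ell\nmid2Xu$ in this set and in $\cP_0$. It shows that we lose only $O(u^{-1}X(\log X)^{-3/2-c_6})=o(\Omega/u)$ primes. The claim follows.

Finally, let $u_1\ne u_2$ lie in $\mathcal U$. A prime in $\Pi_{u_1}\cap\Pi_{u_2}$ avoids the zero class modulo every $\ell<X^{1/20}$, and three distinct classes if also $\ell\in\cP_0$ and $\ell>\log X$. So this intersection has at most $X(\log X)^{-2+o(1)}$ elements. Hence
\[
\#\bigcup_{u\in\mathcal U}\Pi_u\ge\sum_{u\in\mathcal U}\#\Pi_u-X(\log X)^{-9/5+o(1)}\gg\Omega(\log\log X)^{1/2}.\qedhere
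\]
\end{proof}

\section{Proof of Theorem \ref{thm:uniform}}

Again $K_1\ne K_2$. If $G$ is large, we cannot afford to fix $x$ modulo $M$. We prescribe only the Legendre symbols in Lemma \ref{lem:local}(iii), and control the resulting character sums by the next lemma.

\begin{lemma}\label{lem:char}
Fix $0<\epsilon<1$. Let $q>1$ be an odd square-free divisor of $G$, and let $(k,q)=1$. Then, uniformly in $q,k$, and $y$,
\[
\sum_{\substack{n\le X^{1-\epsilon}\\(n,2Dk)=1}}\Biggl|\sum_{\substack{x\equiv y\bmod k\\ n\,\mid\, D-x^2}}\Bigl(\frac xq\Bigr)w\Bigl(\frac xX\Bigr)\Biggr|\le X^{1-\epsilon/4+o(1)}.
\]
\end{lemma}

\begin{proof}
Put $T=\lfloor X^{\epsilon/2}\rfloor$ and $U(u)=T^{-1}\sum_{t=1}^T\leg{u+t}{q}$. Complete periods do not contribute to $U$, and the Gauss sums have modulus at most $\sqrt q$. So Parseval's identity gives $\sum_{u\bmod q}|U(u)|^2\le q/T$, and thus $\sum_{u\bmod q}|U(u)|\le qT^{-1/2}$. We replace $x$ by $x+knt$ and average over $1\le t\le T$. As $w$ has bounded variation, the modulus of the inner sum is at most
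\[
\sum_{0<x<X,\ n\,\mid\, D-x^2}\bigl|U(x\overline{kn})\bigr|+O(\rho(n)T),
\]
with the inverse taken modulo $q$. It therefore suffices to prove the following for given $u$ and $N\le X$. There are at most $X^{1+o(1)}/q$ pairs $(n,x)$ with $N\le n<2N$, $(n,q)=1$, $0<x<X$, $n\mid D-x^2$, and $x\equiv un\bmod q$.

To such a pair we attach the integral form $\Phi(r,s)=((nr+xs)^2-Ds^2)/n$ of discriminant $4D$. As $q^2\mid D$, its values on the lattice $r+us\equiv0\bmod q$ are divisible by $q^2$. Its bilinear form is bounded with respect to the norm $\max\{N^{1/2}|r|,XN^{-1/2}|s|\}$. By Minkowski's Second Theorem the lattice has a basis, independent of $(n,x)$, whose norms have product $O(qX)$. In this basis $\Phi/q^2$ is an integral form of discriminant $4D/q^2$ with middle coefficient $O(X/q)$, and it determines $(n,x)$. Since $D$ is not a square, each middle coefficient leaves $X^{o(1)}$ choices for the other two. As $q\le X$, this gives the required bound.
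\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Lemma \ref{lem:nec} gives $\omega(J_1-J_2)\ll X$. For the lower bound we fix $0<\epsilon<1/10$. Let $G_0$ be the product of the odd primes dividing $G$. We put $a_x=w(x/X)$ if $x\equiv x_0\bmod16$, $(x,Q)=1$, and $\leg x\ell=\epsilon_\ell$ for all $\ell\mid G_0$, and $a_x=0$ otherwise. Here we take $x_0$ in the class given by Lemma \ref{lem:local}(iii) for $\ell=2$. The condition at $\ell\mid G_0$ has the indicator function $\frac12(1-1_{\ell\mid x}+\epsilon_\ell\leg x\ell)$. So $a_x$ is a linear combination, with bounded coefficients, of $X^{o(1)}$ functions
\[
\Bigl(\frac xq\Bigr)1_{x\equiv y\bmod k}\,w\Bigl(\frac xX\Bigr)\qquad\text{with } q\mid G_0\text{ and } k\mid16QG_0/q .
\]
We use (\ref{eq:trivial}) for $q=1$ and Lemma \ref{lem:char} for $q>1$. This gives
\[
\sum_{\substack{d\le X^{1-\epsilon}\\(d,2D)=1}}\Biggl|\sum_{x:\ d\,\mid\, D-x^2}a_x-A\frac{\rho(d)}{d}\Biggr|\le X^{1-\epsilon/4+o(1)},
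\]
where
\[
A=\frac{\widehat w(0)X\varphi(Q)}{16Q}\prod_{\ell\mid G_0}\frac{\ell-1}{2\ell}=X^{1+o(1)}.
\]
We apply Lemmas \ref{lem:sieve} and \ref{lem:regular}(i) with $z=X^{1-3\epsilon}$ and $Y=X^{1-2\epsilon}$. They provide $X^{1+o(1)}$ integers $x$ with $a_x>0$ and $(D-x^2,P(z))=1$.

Such an $x$ is admissible at all primes, except possibly at the prime factors of $D-x^2$ in $\cP_0$. Counted with multiplicity there are at most two of these, since $z^3>D$. Their number is odd, because $B_x$ ramifies at $\ell\in\cP_0$ exactly if $D-x^2$ has odd valuation at $\ell$. So there is exactly one such factor $p$, and it divides the norm of $J_1-J_2$ by Lemma \ref{lem:suff}. As $p\ge z$, it arises from $O(X^{3\epsilon})$ values of $x$. Hence $\omega(J_1-J_2)\ge X^{1-4\epsilon}$ once $X$ is large in terms of $\epsilon$.
\end{proof}

\end{document}
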